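\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mbq}{\mathbf{q}}
\newcommand{\msA}{\mathscr{A}}
\newcommand{\msR}{\mathscr{R}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfk}{\mathfrak{k}}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
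\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The field of a complex reductive quantum group and its dual fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=KAN$ be a connected complex reductive group. We show that the standard quantizations of $K$, $AN$ and $G$ complete to continuous fields of locally compact quantum groups over $(0,\infty)$, with the classical groups as fibers at $q=1$. Their reduced and their full group C$^*$-algebras form continuous fields as well. This strengthens a theorem of De Commer and Flor\'e on $GL(N,\C)$ and extends it to all types. To treat the full group C$^*$-algebras we show that, for $G$ simply connected semisimple and $q\neq1$, the unitary dual of $G_q$ is parametrized by a conjugacy class in $K$ together with an irreducible unitary representation, with real infinitesimal character, of its centralizer in $G$.
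\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected complex reductive group with Iwasawa decomposition $G=KAN$. The regular functions on the underlying real group deform into a Hopf $*$-algebra $\mcO_\mbq^{\R}(G)$, which has quotients $\mcO_\mbq(K)$ and $\mcO_\mbq(AN)$. If $G$ is simply connected semisimple and $q\neq1$, the analytic counterpart of $\mcO_q^\R(G)$ is the Drinfeld double $G_q$ of the compact quantum group $K_q$ \cite{PW90,VY20}. In this description the quantum $AN$ is discrete, whereas its classical limit ought to be a connected solvable group. We want to show that $G_q$, together with its harmonic analysis, nevertheless depends continuously on $q\in(0,\infty)$.

For $G=GL(N,\C)$, De Commer and Flor\'e proved that the three algebras above complete to continuous fields of Hopf C$^*$-algebras \cite[Theorem 4.3 and Corollary 4.4]{DCF18}, after an earlier study of the triangular group in rank one \cite{DCF17}. For the compact factor, continuity is known in all types \cite{Nag00,NT11}. At a fixed $q\ne1$, Lee and Voigt recently obtained the Iwasawa decomposition of the bounded representations of $\mcO_q^\R(G)$ for all simply connected semisimple $G$ \cite[Theorem B]{LV26}. On the dual side, Monk and Voigt used the Plancherel theorem to assemble the algebras $C_r^*(G_q)$ into a continuous field \cite{MV18}. The problem of passing from the field of function algebras to a dual field by means of multiplicative unitaries \cite{Bla96} is raised, but not pursued, in \cite{DCF18}.

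Our main result, Theorem \ref{TheoMain}, improves on \cite{DCF18} in three respects. It holds for every connected complex reductive group. It includes continuity of the Haar weights, and hence of the multiplicative unitaries. Finally, it shows that both dual fields, the reduced one and the full one, are continuous on all of $(0,\infty)$. The last two assertions go beyond \cite{DCF18} also for $GL(N,\C)$. Our reduced field has the same fibers as the one in \cite{MV18}; we do not compare their continuous sections.

The full group C$^*$-algebras are the hardest case, since every irreducible unitary representation has to be deformed in $q$. The unitary dual of $G_q$ was found by Pusz for $SL(2,\C)$ \cite{Pus93}. Arano compared it with that of $G$ for parameters with small imaginary part, and determined it for $SL(N,\C)$ \cite{Ara17}. In Theorem \ref{TheoDual} we reduce it to classical unitary duals for all types and all parameters. The classical groups which occur are the centralizers in $G$ of elements of $K$, and these need not be Levi subgroups. The statement resembles the reduction to real infinitesimal character for affine Hecke algebras \cite{BM93}. Its proof uses the holonomy of a twisted Knizhnik--Zamolodchikov (KZ) equation.

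The \emph{first section} contains general results on Hopf $\msR$-algebras and their duals. In the \emph{second section} we define our algebras and prove their Iwasawa decomposition over the whole parameter space. The \emph{third section} concerns the unitary dual. The main theorem is stated and proved in the \emph{fourth section}.

\emph{Conventions}: We write $\Theta=(0,\infty)$, $q=e^{-h}$ and $\hbar=h/\pi i$. Inner products are linear in the second variable, and $\Sigma$ is the flip. For locally compact quantum groups we follow \cite{KV00}.

\section{Hopf $\msR$-algebras and their dual fields}

\subsection{The density conditions}

We use the framework of \cite[Sections 1 and 2]{DCF18}, in the following form. Let $k$ be the ring of complex rational functions in $\mbq=\mbq^*$ without poles in $\Theta$. It is a principal ideal domain with maximal ideals $(\mbq-q)$, $q\in\Theta$. With the spectral condition $\mbq\geq0$ it is denoted $\msR$.

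Let $\msA$ be a unital $*$-algebra over $k$ with a list of positivity conditions, including $\mbq\geq 0$. Bounded $*$-representations satisfying them are called \emph{admissible}. One calls $\msA$ an \emph{$\msR$-algebra} if it has a \emph{central control}, that is, a positive central element $C$ for which all the seminorms
\[
\|a\|_m=\sup\{\|\pi(a)\|\mid \pi\textrm{ irreducible admissible},\ \pi(C)\leq m\}
\]
are finite. Its \emph{hull} $A_0$ is the closed span of the $f(C)a$, with $f\in C_c(\R)$ and $a\in\msA$, in the direct sum of the irreducible admissible representations. The elements $e=f(C)$ with $0\leq f\leq1$ are called \emph{local units}. We write $A_c$ for the ideal of elements of \emph{bounded support}, those which vanish whenever $\pi(C)$ is large. Each element of $A_c$ is a limit of elements $ea_n$ with $a_n\in\msA$ and $e$ a fixed local unit.

The hull is an upper semicontinuous field over $\Theta$, whose fiber $A_q$ is the hull of $\msA_q=\msA/(\mbq-q)\msA$. One calls $\msA$ \emph{continuous} if this field is continuous, \emph{type $I$} if $A_0$ is type $I$, and \emph{strongly C$^*$-faithful} if the admissible representations separate $\msA$ and every $\msA_q$. A \emph{Hopf $\msR$-algebra} is an $\msR$-algebra with a Hopf $*$-algebra structure over $k$ whose coproduct and counit preserve admissibility. If it is type $I$, the hull of $\msA\otimes_k\msA$ is $B_0=A_0\otimes_{C_0(\Theta)}A_0$, and $\Delta$ extends to a map $A_0\to M(B_0)$.

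We first remove the assumptions on the control from \cite[Proposition 2.17]{DCF18}.

\begin{Prop}\label{PropDens}
Let $\msA$ be a type $I$ Hopf $\msR$-algebra. The spans of $(A_c\otimes1)\Delta(A_c)$ and $(1\otimes A_c)\Delta(A_c)$ lie in $B_c$. Every $y\in B_c$ is the limit of a sequence in either span with uniformly bounded supports. In particular, $A_0$ is a field of Hopf C$^*$-algebras.
\end{Prop}
\begin{proof}
Using the antipode, write $1\otimes C=\sum_i(b_i\otimes1)\Delta(a_i)$. Let $e$ be a local unit supported in $C\leq m$, and put $p=(e\otimes1)\Delta(e)$. Suppose that $p$ is non-zero in an irreducible representation $\pi\otimes\pi'$. Then $\pi(C)\leq m$, and the range of $\Delta(e)$ contains a unit vector $\zeta$. As $\|\Delta(a)\zeta\|\leq\|a\|_m$ for all $a\in\msA$, we get
\[
\pi'(C)=\|(1\otimes C)\zeta\|\leq\sum_i\|b_i\|_m\|a_i\|_m.
\]
So $p\in B_c$, which gives the first inclusion.

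Given $y\in B_c$, choose $e$ with $yp=y$. Approximate $y$, uniformly on the support of $p$, by elements $\sum_j(b'_j\otimes1)\Delta(a'_j)$ of $\msA\otimes_k\msA$. Then $\sum_j(b'_je\otimes1)\Delta(a'_je)$ approximates $y$. For the other span, use the inverse of the antipode.
\end{proof}

\begin{Lem}\label{LemCont}
Let $\msA$ be an $\msR$-algebra, and let $\varphi_q$ be faithful positive functionals on the images of $A_c$ in the $A_q$. If $q\mapsto\varphi_q(a_q)$ is continuous for all $a\in A_c$, then $\msA$ is continuous.
\end{Lem}
\begin{proof}
The GNS-representations are faithful, so $\|a_q\|^2$ is the supremum of $\varphi_q(b^*a^*ab)/\varphi_q(b^*b)$ over the $b\in A_c$ with $b_q\neq0$. It is therefore lower semicontinuous.
\end{proof}

\subsection{Convolution algebras}

We use the following strong notion of continuity for a family of quantum groups.

\begin{Def}\label{DefField}
The hull of a continuous type $I$ Hopf $\msR$-algebra $\msA$ is a \emph{continuous field of locally compact quantum groups} if its fibers are reduced C$^*$-algebraic quantum groups, whose left Haar weights $\varphi_q$ can be normalized so that the following holds.
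\begin{enumerate}
\item For $a\in A_c$, the function $q\mapsto\varphi_q(a_q)$ is finite and continuous.
\item The modular groups and the scaling groups are the fibers of pointwise norm-continuous automorphism groups $\sigma,\tau$ of $A_0$ fixing the local units. The unitary antipodes are the fibers of an anti-automorphism $\kappa$ preserving $A_c$.
\item One has $\varphi\tau_t=\varphi$, and $\varphi\kappa=\varphi(d\cdot d)$ for a positive grouplike $d\in\msA$.
\end{enumerate}
\end{Def}

Fix such a field, and let $\Lambda:A_c\to\mathcal{E}$ be the Hilbert $C_0(\Theta)$-module defined by $\varphi$. By Proposition \ref{PropDens} and left invariance, the formula
\[
\mathbb{W}^*(\Lambda(a)\otimes\Lambda(b))=(\Lambda\otimes\Lambda)(\Delta(b)(a\otimes1))
\]
defines a unitary on $\mathcal{E}\otimes_{C_0(\Theta)}\mathcal{E}$. So the multiplicative unitaries of the fibers form a continuous field.

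Let $L^\infty_q$ be the von Neumann algebra of the fiber at $q$, and $L^1_q$ its predual. For $\omega\in L^1_q$ put
\[
\|\omega\|_r=\|(\omega\otimes\id)\mathbb{W}_q\|,\qquad \|\omega\|_u=\sup_{\mcV}\|(\id\otimes\omega)\mcV\|,
\]
where $\mcV$ runs over the unitary corepresentations. The completions in these norms are the reduced and the full group C$^*$-algebra. We recall from \cite{Kus01} that unitary corepresentations correspond to non-degenerate $*$-representations of the dense subalgebra $L^1_{q,\sharp}$ on which the involution $\omega^\sharp=\overline{\omega}\kappa\tau_{-i/2}$ is defined.

\begin{Def}
We let $\mcL$ be the closure, in the norm $\sup_q\|\omega_q\|_1$, of the space of families $\omega_x=(\varphi_q(x_q\,\cdot))_q$ with $x\in A_c$.
\end{Def}

\begin{Lem}\label{LemL}
The space $\mcL$ has dense image in each $L^1_q$. It is closed under convolution and under $\omega\mapsto\overline\omega,\,\omega\kappa,\,\omega\tau_t$. For $\omega\in\mcL$, the function $q\mapsto\|\omega_q\|_1$ is upper semicontinuous.
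\end{Lem}
\begin{proof}
If $e$ is a local unit with $ex=x$, then $\omega_x=\langle\Lambda(x^*),\cdot\,\Lambda(e)\rangle$, so $\|\omega_{x,q}\|_1\leq\|x\|\varphi_q(e^2)$. If $a,b\in A_c$ and $b$ is entire for $\sigma$, then $\varphi(a^*\cdot b)=\omega_{\sigma_i(b)a^*}$. By approximation, $\mcL$ contains all vector functionals of $\mathcal{E}$. Together with Definition \ref{DefField}(3), this gives density and stability under the three maps. For convolution, approximate $x\otimes x'$ as in Proposition \ref{PropDens} and use $(\varphi\otimes\varphi)((b\otimes1)\Delta(ay))=\varphi(b)\varphi(ay)$.

Let $q_n\to q$, take contractions $y_n\in L^\infty_{q_n}$, and fix a free ultrafilter. By continuity of $\varphi$, the formula
\[
\langle\Lambda(a_q),y\Lambda(b_q)\rangle=\lim_n\langle\Lambda(a_{q_n}),y_n\Lambda(b_{q_n})\rangle,\qquad a,b\in A_c,
\]
defines a contraction $y$. For entire $c\in A_c$, right multiplication by $c$ has right multiplication by $\sigma_i(c)^*$ as its adjoint. Both preserve $A_c$ and commute with the $y_n$, so they commute with $y$. Hence $y\in L^\infty_q$, and $\lim_n\omega_{q_n}(y_n)=\omega_q(y)$ for all $\omega\in\mcL$. Choosing $y_n$ with $\omega_{q_n}(y_n)=\|\omega_{q_n}\|_1$ proves the last claim.
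\end{proof}

\begin{Prop}\label{PropSemi}
For $\omega\in\mcL$, the function $q\mapsto\|\omega_q\|_r$ is lower semicontinuous, and $q\mapsto\|\omega_q\|_u$ is upper semicontinuous.
\end{Prop}
\begin{proof}
The operators $(\omega_q\otimes\id)\mathbb{W}_q$ have continuous matrix coefficients with respect to $\mathcal{E}$, which gives the first claim.

For the second, let $q_n\to q$, take a unitary corepresentation at each $q_n$, and let $\Pi$ be an ultraproduct of the associated representations of $\mcL$. By Lemma \ref{LemL} we have $\|\Pi(\omega)\|\leq\|\omega_q\|_1$, so $\Pi$ induces a contractive representation of $L^1_q$. It suffices to show that it preserves the involution. Put
\[
\omega^{(j)}=j\pi^{-1/2}\int e^{-j^2t^2}\omega\tau_t\,dt.
\]
Then $(\omega^{(j)})^\sharp$ is the integral of $\overline\omega\kappa\tau_t$ against a complex translate of the same Gaussian. Both operations preserve $\mcL$ and are bounded on $L^1_q$. So the identity $\Pi((\omega^{(j)})^\sharp)=\Pi(\omega^{(j)})^*$ extends from $\mcL$ to $L^1_q$. For $\omega\in L^1_{q,\sharp}$ we have $(\omega^{(j)})^\sharp=(\omega^\sharp)^{(j)}$, and we let $j\to\infty$.
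\end{proof}

\section{The Hopf $\msR$-algebras $\mcO_\mbq(K)$, $\mcO_\mbq(AN)$ and $\mcO^\R_\mbq(G)$}

\subsection{Definitions}

Let $K$ be a compact connected Lie group with complexification $G$. Fix a maximal torus $\T$ with Weyl group $\mcW$, and positive roots with half sum $\rho$. An invariant inner product on $i\mfk$ identifies $\mfa=i\,\mathrm{Lie}(\T)$ with its dual. We choose it so that the character lattice $P\subseteq\mfa$ satisfies $(P,P)\subseteq\Z$, and $(\alpha,\alpha)\in2\Z$ for all roots $\alpha$. Let $\widetilde P$ be the group of all $\lambda\in\mfa$ which are integral on the coroots, and let $P^+,\widetilde P^+$ be the sets of dominant elements. We also fix a translation invariant total order on $P$ for which the positive roots are positive.

The quantized enveloping algebra $U_q$ has generators $E_i,F_i$ and $q^\mu$, $\mu\in P$, where $q^\mu$ acts on the weight space $V[\eta]$ of a module by $q^{(\mu,\eta)}$. Our conventions are
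\[
\Delta(E_i)=E_i\otimes1+q^{\alpha_i}\otimes E_i,\qquad\Delta(F_i)=F_i\otimes q^{-\alpha_i}+1\otimes F_i,\qquad E_i^*=q^{-(\alpha_i,\alpha_i)/2}F_iq^{\alpha_i},
\]
so that $S^2=\Ad(q^{-2\rho})$. The $R$-matrix satisfies $R\Delta=\Delta^{\mathrm{op}}R$ and $R^*=R_{21}$. It is the sum of the operator $Q$, which acts on $V[\mu]\otimes W[\eta]$ by $q^{-(\mu,\eta)}$, and of terms raising the weight in the first leg and lowering it in the second.

The modules $V_\lambda$, $\lambda\in P^+$, their invariant Hermitian forms and their $R$-matrices are defined over $k$, and specialize to the usual ones at every $q\in\Theta$ \cite{Lus93}. Their tensor products and duals decompose over $k$ as they do classically. Indeed, the highest weight vectors of a given weight form a direct summand of the classical rank, so the decomposition map is bijective modulo every maximal ideal. Below, $V$ and $W$ are finite direct sums of such modules, and $v_\lambda$ is a highest weight unit vector.

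The Hopf algebra $\mcO_\mbq(G)=\oplus_{\lambda\in P^+}\End_k(V_\lambda)^*$ is spanned by the entries $X(\xi,\eta)$ of corepresentations $X_V$, which are natural in $V$. Writing $X_1,X_2$ for $X_V,X_W$ acting on the two legs of $V\otimes W$, we have $X_{V\otimes W}=X_1X_2$.

\begin{Def}
We let $\mcO^\R_\mbq(G)$ be the quantum double of two copies of $\mcO_\mbq(G)$, with generating matrices $X_V$ and $Y_V$, cross relations $RX_1Y_2=Y_2X_1R$ and involution $X_V^*=Y_V^{-1}$.

We let $\mcO_\mbq(K)$ be its quotient by the relations $X_V=Y_V$, and write $U_V$ for the image of $X_V$.

We let $\mcO_\mbq(AN)$ be the quotient in which the image $T_V$ of each $X_V$ is block upper triangular for the ordered weight decomposition, with selfadjoint diagonal blocks. Here we impose the spectral condition that these blocks be positive.
\end{Def}

Upper triangular means weakly raising the weight. We denote the quotient maps by $\pi_K$ and $\pi_{AN}$. As a $k$-module, $\mcO^\R_\mbq(G)$ is $\mcO_\mbq(G)\otimes_k\mcO_\mbq(G)$ \cite[Section 10.2]{KS97}, so it is free, and its fiber at $1$ consists of the real regular functions on $G$. We have
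\begin{equation}\label{EqRel}
RX_1X_2=X_2X_1R,\qquad X_2^*RX_1=X_1RX_2^*.
\end{equation}
For $K=U(N)$ these are the algebras of \cite{DCF18}, up to an extension of scalars which changes neither the fibers nor the hulls.

Projection onto the trivial summand gives an invariant functional $\Phi:\mcO_\mbq(K)\to k$. The C$^*$-envelope $C(K_q)$ contains $\mcO_q(K)$, is type $I$, and has $\Phi_q$ as a faithful state \cite{KoSo98}, \cite[Theorem 2.7.14]{NT13}. These facts pass from simply connected groups to $K$ through a finite covering
\begin{equation}\label{EqCover}
K'=K_{\mathrm{sc}}\times U(1)^n\to K
\end{equation}
with $K_{\mathrm{sc}}$ simply connected semisimple.

\begin{Lem}\label{LemAN}
The $k$-module $\mcO_\mbq(AN)$ is free, and the diagonal block of $T_V$ on $V[\mu]$ is $1\otimes a_\mu$ for a grouplike $a_\mu$. The fiber at $1$ is the algebra of real regular functions on $AN$. For $q\neq1$, the assignment $T_V\mapsto R\in\End(V)\otimes U_q$ is an isomorphism $\mcO_q(AN)\cong U_q^{\mathrm{cop}}$. The irreducible admissible representations are then the finite dimensional modules $(V_\lambda,\pi_\lambda)$ with $\lambda\in\widetilde P^+$.
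\end{Lem}
\begin{proof}
Let $\mathscr{B}$ be the quotient of $\mcO_\mbq(G)$ in which all $X_V$ are upper triangular. Fix $\mu\in P$, and let $v_{-\lambda}$ be the lowest weight vector of $V_\lambda^*$. Evaluation at the cyclic vector $v_{-\lambda}\otimes v_{\lambda+\mu}$ maps the module homomorphisms $V_\lambda^*\otimes V_{\lambda+\mu}\to V$ to $V[\mu]$, injectively in every fiber. For sufficiently dominant $\lambda$ the ranks agree, so the map is bijective over $k$. Hence for $\eta\in V[\mu]$ and $\xi\in V$ there is $\xi'\in V_\lambda^*$ with
\[
X(\xi,\eta)=X(\xi',v_{-\lambda})X(v_{\lambda+\mu},v_{\lambda+\mu})\quad\textrm{in }\mathscr{B}.
\]
Now $v_{-\lambda}$ generates $V_\lambda^*$ under the $E_i$. So an element of right weight $\mu$, in $\mathscr{B}$ or in one of its fibers, is zero once it vanishes on all monomials in the $E_i$.

Consequently the components of $\mathscr{B}$ for the left and right weight gradings embed in free modules of finite rank, and so are free. The diagonal blocks are of the form $1\otimes a_\mu$, with $a_\mu a_\eta=a_{\mu+\eta}$. The fiber $\mathscr{B}_q$ is the algebra of matrix coefficients restricted to the Borel subalgebra.

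By triangularity of $R$, the pairing which defines the double descends to $\mathscr{B}$ and its conjugate $\overline{\mathscr{B}}$. In their double $\mathscr{B}\otimes_k\overline{\mathscr{B}}$, the elements $a_\mu^{-1}a_\mu^*$ are central by \eqref{EqRel}. Setting them equal to $1$ gives
\[
\mcO_\mbq(AN)=\mathscr{N}\otimes_kk[P]\otimes_k\overline{\mathscr{N}},
\]
where $\mathscr{N}\subseteq\mathscr{B}$ is the part of right weight zero. This proves freeness and identifies the fiber at $1$. For $q\neq1$, non-degeneracy of the Drinfeld pairing shows that $T_V\mapsto R$ maps $\mathscr{B}_q$ bijectively onto the negative Borel part of $U_q$, with $a_\mu\mapsto q^{-\mu}$. The triangular decomposition of $U_q$ gives the stated isomorphism.

In a bounded representation of $U_q$, all long monomials in the $E_i$, or in the $F_i$, vanish. Indeed, they are eigenvectors of the bounded invertible map $\Ad(q^{2\rho})$ with eigenvalues tending to $0$ or $\infty$. Orthogonal $q^\mu$-invariant subspaces of $\cap_i\ker E_i\ne0$ generate orthogonal subrepresentations. So an irreducible admissible representation is a finite dimensional highest weight module with real highest weight. Conversely, all $V_\lambda$ are unitarizable.
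\end{proof}

\subsection{Central controls and the Iwasawa decomposition}

Put
\[
Z_V=X_V^*X_V,\qquad \tr_V=\frac{\Tr(\mbq^{2\rho}\,\cdot)}{\Tr(\mbq^{2\rho})},\qquad C_V=(\tr_V\otimes\id)Z_V.
\]
Fix a module $V_*$ which is faithful and self-dual at $q=1$, and put $C=\mbq+\mbq^{-1}+C_{V_*}$.

\begin{Lem}\label{LemControl}
The matrices $X_1R$ and $Z_2$ commute, and the $C_V$ are central. Each of the three algebras is a Hopf $\msR$-algebra with central control $C$.
\end{Lem}
\begin{proof}
By \eqref{EqRel}, $X_1RX_2^*X_2=X_2^*RX_1X_2=X_2^*X_2X_1R$. The formula for $S^2$ gives $\tr_W(x_{(2)}zS^{-1}(x_{(1)}))=\varepsilon(x)\tr_W(z)$, and hence $(\id\otimes\tr_W)(R(1\otimes z)R^{-1})=\tr_W(z)1$. Applying $\tr_W$ to $Z_2=X_1RZ_2R^{-1}X_1^{-1}$, we see that the selfadjoint element $C_W$ commutes with every $X_V$.

Every $V_\lambda$ with $\lambda\in P^+$ is a summand of a tensor power of $V_*$, so the entries of $X_{V_*}$ generate $\mcO^\R_\mbq(G)$ as a $*$-algebra over $k$. A bound on $C$ confines $q$ to a compact set and bounds these entries. Thus $C$ is a control. The coproduct and counit preserve the spectral conditions because the $a_\mu$ are grouplike.
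\end{proof}

Let $E_l=(\Phi\pi_K\otimes\id)\Delta$ and $E_r=(\id\otimes\Phi\pi_K)\Delta$ be the left and right averages over $K$. The algebra $\mcO^\R_\mbq(G)$ is spanned by the entries of the $X_V^*(y\otimes1)X_W$ with $y\in\Hom_k(W,V)$, and $E_l$ replaces $y$ by an intertwiner. With the orthogonality relations, this gives
\begin{equation}\label{EqAv}
E_l(\mcO^\R_\mbq(G))=\mathrm{span}_k\{\textrm{entries of the }Z_{V_\lambda}\},\qquad(\id\otimes E_r)Z_{V_\lambda}=1\otimes C_{V_\lambda}.
\end{equation}

For fixed $q\neq1$ and simply connected semisimple $G$, the extension of representations in the next result is contained in \cite[Theorem B]{LV26}. We give a direct argument which applies to all $q$ and $G$.

\begin{Prop}\label{PropIwa}
The map $\iota=(\pi_K\otimes\pi_{AN})\Delta$ induces an isomorphism of hulls
\[
C_{0,\mbq}(G)\cong C_{0,\mbq}(K)\otimes_{C_0(\Theta)}C_{0,\mbq}(AN).
\]
The three algebras are type $I$ and strongly C$^*$-faithful.
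\end{Prop}
\begin{proof}
An invertible block matrix $X$ over a unital C$^*$-algebra is uniquely a product $UT$, with $U$ unitary and $T$ block upper triangular with positive invertible diagonal blocks. One obtains $T$ from $X^*X$ by taking successive Schur complements, so its entries lie in the C$^*$-algebra generated by those of $X^*X$.

Take a bounded $*$-representation of $\mcO_q^\R(G)$ and factor $X_V=U_VT_V$ in it. By uniqueness, the factors are natural in $V$. Let $D_V$ be the block diagonal part of $T_V$. In the first leg, $T_1R$ is upper triangular with positive diagonal $D_1Q$. So $U_1\cdot T_1R$ is the factorization of $X_1R$. By Lemma \ref{LemControl}, the selfadjoint operator $Z_2$ therefore commutes with $U_1$ and with $D_1Q$.

The first of these relations shows that the entries of $U_V$ commute with those of $T_W$ and $T_W^*$. For the second, note that the unitaries $(D_1Q)^{it}$ are block diagonal in the second leg and commute with $Z_2$. By uniqueness they commute with $T_2$, hence with $D_2$. So $D_1$ commutes with $D_2$.

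It follows that $T_1T_2$ is upper triangular on $V\otimes W$ with positive diagonal $D_1D_2$. Since $X_{V\otimes W}=U_1U_2T_1T_2$, we get $U_{V\otimes W}=U_1U_2$ and $T_{V\otimes W}=T_1T_2$. Thus $U$ is a representation of $\mcO_q(K)$. Substituting $U_2^*RU_1=U_1RU_2^*$ into \eqref{EqRel} gives $T_2^*RT_1=T_1RT_2^*$, so $T$ is an admissible representation of $\mcO_q(AN)$.

Now $\iota(C)=1\otimes C$ is a central control for the tensor product, so $\iota$ induces a map of hulls. It is injective because every irreducible representation extends. It is surjective on each fiber, hence surjective, because $U_V$ and $T_V$ are recovered from $\iota(X_V)=U_VT_V$ by the factorization. Both tensor factors are type $I$, hence so is $C_{0,\mbq}(G)$.

As all three algebras are free over $k$, faithfulness can be checked on fibers. The only case not yet covered is $\mcO_q^\R(G)$ for $q\ne1$, where we need $\ker\iota=0$. This kernel is a Hopf module over $\mcO_q(G)$, for multiplication by the $X_V$ and the coaction $(\pi_K\otimes\id)\Delta$. It is therefore generated by its coinvariants. By \eqref{EqAv}, it remains to note that the entries of the matrices $\iota(Z_{V_\lambda})=R_{21}R\in\End(V_\lambda)\otimes U_q$, $\lambda\in P^+$, are linearly independent. This is the factorizability of $U_q$, see \cite[Chapter 3]{VY20}.
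\end{proof}

\section{The unitary dual of $G_q$}\label{SecDual}

In this section $K$ is simply connected semisimple and $q\neq1$.

\subsection{Modules and principal series}

The relation $RU_1U_2=U_2U_1R$ gives
\[
(\pi_\lambda\pi_{AN}\otimes\pi_K)\Delta(a)=U_{V_\lambda}\big((\pi_K\otimes\pi_\lambda\pi_{AN})\Delta(a)\big)_{21}U_{V_\lambda}^*,
\]
as one checks on the $X_V$. So Proposition \ref{PropIwa} identifies the fiber at $q$ with the Drinfeld double $G_q$.

We describe its representations in the usual way. A \emph{$G_q$-module} is a direct sum $H$ of modules $V_\lambda$ with a \emph{half-braiding}: natural $U_q$-isomorphisms $c_V:H\otimes V\to V\otimes H$ satisfying $c_{V\otimes W}=(1\otimes c_W)(c_V\otimes1)$. It is \emph{admissible} if each $V_\lambda$ has finite multiplicity, and \emph{unitarizable} if the $c_V$ are unitary for some invariant inner product. In the latter case the corresponding unitary corepresentation is
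\begin{equation}\label{EqCorep}
\mcV=(U_H)_{12}(T^H)_{13},\qquad(\id\otimes\pi_\lambda)T^H=\Sigma c_{V_\lambda}.
\end{equation}

Let $\mu\in P$ and $\nu\in\T_\C=\T e^{\mfa}$. We write $\nu^\eta$ for the value of a character $\eta$ at $\nu$. The \emph{principal series} $\Gamma(\mu,\nu)$ is the space of elements of left weight $\mu$ in $\mcO_q(K)$, with $U_q$ acting by right translation. Its half-braiding is determined, through Frobenius reciprocity, by
\begin{equation}\label{EqPS}
(\id\otimes\varepsilon)c_V=q^{-2\rho}\nu\,(\varepsilon\otimes\id).
\end{equation}
This is the principal series of \cite{VY20} with left and right interchanged. Let $L(\mu,\nu)$ be its irreducible subquotient containing the $K_q$-type of extremal weight $\mu$. We use the following classification, which rests on work of Joseph and Letzter \cite{JL95}. It is usually stated for $q<1$, but $K_q\cong K_{1/q}$.

\begin{Theorem}[\cite{Ara17,Ara18,VY20}]\label{TheoClass}
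The $K_q$-finite part of an irreducible unitary representation of $G_q$ is an irreducible admissible module. Every irreducible admissible module is isomorphic to some $L(\mu,\nu)$, and $L(w\mu,w\nu)\cong L(\mu,\nu)$ for $w\in\mcW$.
\end{Theorem}

For $s\in\T$, let $K_s$ and $G_s$ be its centralizers in $K$ and $G$. They are connected. By a \emph{$G_s$-module} we mean an admissible Harish-Chandra module $M$ for the real group $G_s$. It carries two commuting complex linear actions $x\mapsto x^L,x^R$ of $\mfg_s$. Their sum is the complexified action of $\mfk_s$, while $x\in i\mfk_s$, as an element of the real Lie algebra, acts by $x^L-x^R$.

For $\mu\in P$ and $\gamma\in\mfa$, let $I_s(\mu,\gamma)$ be the $G_s$-module obtained by normalized induction from the character $ze^x\mapsto z^\mu e^{(\gamma,x)}$ of $\T e^{\mfa}$. It has finite length and infinitesimal character $(\frac{\mu+\gamma}2,\frac{\mu-\gamma}2)$, and it is irreducible for a dense set of $\gamma\in\mfa$. The composition factors of these modules are precisely the irreducible $G_s$-modules with \emph{real infinitesimal character} \cite{Duf75}.

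We will construct an exact functor $\KZ_s^q$ from $G_s$-modules to admissible $G_q$-modules, for which $\KZ^q_s(M)$ has the $K$-types of $\Ind_{K_s}^KM$, and prove the following.

\begin{Theorem}\label{TheoDual}
Let $s\in\T$ run through representatives of the conjugacy classes of $K$, and let $M$ run through the irreducible $G_s$-modules with real infinitesimal character. Then $\KZ^q_s(M)$ runs exactly once through the irreducible admissible $G_q$-modules. Moreover, $\KZ^q_s(M)$ is unitarizable if and only if $M$ is.
\end{Theorem}

\subsection{The twisted KZ-equation}

Let $t=\sum x_j\otimes x_j$ for an orthonormal basis of $i\mfk$, and let $\Omega=\sum x_j^2$. Define $t^s$ and $\Omega^s$ likewise for $i\mfk_s$. We write $\mcP(u',u)$ for parallel transport from $u$ to $u'$ for the differential equation under consideration. For bounded skew-adjoint $a,b$, Drinfeld's associator is
\[
\Psi(a,b)=\lim_{\eps\to0}\eps^{-b}\,\mcP(1-\eps,\eps)\,\eps^{a},\qquad\textrm{for the equation }f'=\Big(\frac au+\frac b{u-1}\Big)f.
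\]

We need the Drinfeld--Kazhdan--Lusztig equivalence in the continuous form of \cite[Lemma 1.1 and Theorem 2.1]{NT11}. The Hilbert spaces $V_\lambda$ can be identified for all $q$ in such a way that the $E_i,F_i$ depend continuously on $q$. There are then natural unitaries $\mcF^q$ from the classical to the quantum tensor product $V\otimes W$, continuous in $q$ and with $\mcF^1=1$, which transform the trivial associativity constraint into $\Psi(\hbar t_{12},\hbar t_{23})$ and the braiding $\Sigma R$ into $\Sigma e^{ht}$. (Our $R$ is the standard $R$-matrix for the parameter $q^{-1}=e^h$.) So it suffices to construct half-braidings on $K$-modules with respect to this associator.

Write $t=t^s+\sum_{0<\theta<1}t^{(\theta)}$, where $\Ad(s)\otimes\id$ acts on $t^{(\theta)}$ by $e^{2\pi i\theta}$, and put
\[
r(u)=\pi\cot(\pi u)\,t^s+\sum_{0<\theta<1}\frac{\pi e^{\pi i(2\theta-1)u}}{\sin\pi u}\,t^{(\theta)}.
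\]
This is a variant of the trigonometric $r$-matrices of \cite{BD82}; for the monodromy of the ordinary trigonometric KZ-equations, see \cite{EG07}. The function $r$ is $K_s$-invariant, is selfadjoint for real $u$, and has residue $t$ at $0$. Moreover
\begin{equation}\label{Eqr}
r(u+1)=(\Ad(s)\otimes\id)r(u),\qquad r_{21}(-u)=-r(u),\qquad r(\pm i\infty)=\mp\pi i\,t^s.
\end{equation}

Let $M$ be a $G_s$-module, with an auxiliary $K_s$-invariant inner product. Let $H=\Ind_{K_s}^KM$ be the space of $K$-finite functions $f:K\to M$ with $f(gl)=l^{-1}f(g)$ for $l\in K_s$. We identify
\[
H\otimes V=\Ind_{K_s}^K(M\otimes V),\qquad(f\otimes v)(g)=f(g)\otimes g^{-1}v.
\]
On the right hand side, leg $0$ refers to the action of $\mfg$ by differentiating right translations, and leg $1$ to the pointwise action on $V$. Let $t^L,t^R$ be the two pointwise actions of $t^s$ on $M\otimes V$, and put $D=\pi i(t^L-t^R)$. Then
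\begin{equation}\label{EqLegs}
t_{01}=-t_{HV}-\Omega_V,\qquad t^s_{01}=-t^L-t^R-\Omega^s_V,
\end{equation}
where $t_{HV}$ is the action of $t$ on the tensor product of the $K$-modules $H$ and $V$. Consider the equation
\begin{equation}\label{EqKZ}
f'(u)=\hbar\,(r_{10}(u)+D)f(u).
\end{equation}
Its coefficients commute with $K$, so it splits into equations on the finite dimensional isotypic components. As $\hbar t_{01}$ is skew-adjoint, the limit
\[
\Xi_V=\lim_{\eps\to0}\eps^{-\hbar t_{01}}\,s_1^{-1}\,\mcP(1-\eps,\eps)\,\eps^{\hbar t_{01}}
\]
exists on each component. It is invertible, natural in $V$ and $M$, and continuous in $q$ and $D$.

\begin{Prop}\label{PropKZ}
The maps $\Sigma\,\Xi_V$ form a half-braiding on $H$ for the associator $\Psi$. It is unitary if $M$ is unitary.
\end{Prop}

We let $\KZ^q_s(M)$ be the resulting $G_q$-module, so $c_V=\mcF^q\,\Sigma\,\Xi_V\,(\mcF^q)^*$.

\begin{proof}
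If $M$ is unitary, then $D$ is selfadjoint and \eqref{EqKZ} has skew-adjoint coefficients on $(0,1)$. This gives the second claim.

For the first, put $u_0=0$ and $r_{jl}=r_{jl}(u_j-u_l)$. On $H\otimes V\otimes W=\Ind(M\otimes V\otimes W)$, consider the system
\begin{equation}\label{EqKZ2}
\partial_1f=\hbar(r_{10}+r_{12}+D_1)f,\qquad\partial_2f=\hbar(r_{20}-r_{12}+D_2)f.
\end{equation}
We claim that it is flat. The derivative terms in the curvature cancel, and $[r_{12},D_1+D_2]=0$ by $K_s$-invariance. What remains is a multiple of
\[
\big([r_{12},r_{10}]+[r_{12},r_{20}]+[r_{10},r_{20}]\big)+[D_1,D_2].
\]
By invariance of $t$, the expression in parentheses has no poles as a function of $u_1$. It is bounded by \eqref{Eqr}, so it equals its limit $\pi^2[t^s_{12},t^s_{20}]$ at $u_1=i\infty$. Next,
\[
[D_1,D_2]=-\pi^2[t^s_{M1},t^s_{M2}]=\pi^2[t^s_{12},t^s_{M2}].
\]
On $K_s$-equivariant functions we have $t^s_{20}+t^s_{M2}=-t^s_{12}-\Omega^s_W$, which commutes with $t^s_{12}$. This proves flatness.

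We now follow Drinfeld's derivation of the hexagon identity \cite{Dri89}. In the triangle $0<u_2<u_1<1$, take the closed polygon with vertices
\[
(\eps+\eps^2,\eps),\quad(\eps,\eps^2),\quad(1-\eps,\eps^2),\quad(1-\eps^2,\eps),\quad(1-\eps^2,1-\eps),\quad(1-\eps+\eps^2,1-\eps).
\]
Whenever $u_j$ is near $1$, replace it by $u_j-1$ and apply $s_j^{-1}$; by \eqref{Eqr} this preserves the system. At each vertex, one pair $jl$ among $u_0,u_1,u_2$ is then at distance $\eps^2$. In order, these pairs are $12,02,02,01,01,12$. Normalize transports at that vertex by the unitary $\eps^{\hbar(t_{01}+t_{02}+t_{12})}\eps^{\hbar t_{jl}}$.

On a fixed isotypic component all transports are bounded uniformly in $\eps$, since the coefficients are skew-adjoint up to a bounded term. So we may neglect changes of the coefficients whose integral is $O(\eps)$.

The three short sides have length $O(\eps)$, and on them \eqref{EqKZ2} differs from the rational KZ-system by bounded terms. The normalized transport from a vertex with pair $jl$ to one with pair $j'l'$ therefore tends to $\Psi(\hbar t_{jl},\hbar t_{j'l'})$.

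On the three long sides, merging the two close points changes the coefficients by $O(\eps^2/\sin^2\pi u)$, whose integral is $O(\eps)$. The action $x_0$ on $H\otimes V$ becomes $x_0+x_2$ on $\Ind(M\otimes V\otimes W)$, and similarly for $H\otimes W$. So the merged equations are \eqref{EqKZ} for $V$, $W$ and $V\otimes W$ respectively. Each commutes with the relevant $t_{jl}$, so the normalized transports tend to $\Xi_V$, $\Xi_W$ and $\Xi_{V\otimes W}^{-1}$. Flatness now gives
\[
\Xi_{V\otimes W}=\Psi(\hbar t_{01},\hbar t_{12})\,\Xi_W\,\Psi(\hbar t_{02},\hbar t_{01})\,\Xi_V\,\Psi(\hbar t_{12},\hbar t_{02}).
\]
Finally, $t_{02}-t_{HV}=-(t_{HV}+t_{HW}+t_{12})-\Omega_W$ commutes with all the arguments of the associators, and so does $t_{01}-t_{HW}$. We may therefore replace $t_{02}$ by $t_{HV}$ and $t_{01}$ by $t_{HW}$. The result is the hexagon identity for a half-braiding.
\end{proof}

\subsection{Irreducibility}

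Work on a multiplicity space $E=\Hom_K(V',H\otimes V)$, with $V$ and $V'$ irreducible. The eigenvalues of $\hbar t_{01}$ are imaginary, so \eqref{EqKZ} has a fundamental solution $F(u)=F_0(u)u^{\hbar t_{01}}$, where $F_0$ is holomorphic and invertible on $|\mathrm{Re}\,u|<1$ and $F_0(0)=1$. By the definition of $\Xi_V$,
\begin{equation}\label{EqShift}
s_1^{-1}F(u+1)=F_0(u)(-u)^{\hbar t_{01}}\,\Xi_V,\qquad-1<u<0.
\end{equation}
By \eqref{Eqr} and \eqref{EqLegs}, the coefficient of \eqref{EqKZ} tends at $\pm i\infty$ to
\[
b_+=h(2t^L+\Omega^s_V),\qquad b_-=-h(2t^R+\Omega^s_V).
\]

Suppose $M=I_s(\mu,\gamma)$, and regard $V$ as a $G_s$-module with $x^L=0$. Then $M\otimes V$ has a filtration with subquotients $I_s(\mu+\eta,\gamma-\eta)$, each occurring $\dim V[\eta]$ times. The operator $2t^R+\Omega^s_V$ is the difference of the right Casimir operators of $M\otimes V$ and $M$. Hence on the subquotient indexed by $\eta$,
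\begin{equation}\label{EqEigen}
s_1=s^\eta,\qquad b_-=-h(\mu-\gamma+\eta,\eta).
\end{equation}
There is a similar formula for $b_+$. In particular, $b_+$ and $b_-$ have real eigenvalues whenever $M$ is irreducible with real infinitesimal character.

\begin{Prop}\label{PropIrr}
Let $M,M'$ be irreducible modules with real infinitesimal character for $G_s$ and $G_{s'}$. Then $\KZ^q_s(M)$ is irreducible. If $\KZ_s^q(M)\cong\KZ_{s'}^q(M')$, then $s$ and $s'$ are conjugate. If $s=s'$, every such isomorphism is induced by an isomorphism $M\to M'$.
\end{Prop}
\begin{proof}
Let $H'$ be a submodule of $H=\KZ^q_s(M)\oplus\KZ^q_{s'}(M')$. We use the notation above for the direct sum of the two equations. We claim that $H'\otimes V$ is invariant under $s_1$ and $D$.

The subspace $E'=\Hom_K(V',H'\otimes V)$ of $E$ is invariant under $\Xi_V$ and, by \eqref{EqLegs}, under $t_{01}$. Let $\zeta\in\bigwedge^{\dim E'}E$ span its top exterior power. For the induced actions we have $\hbar t_{01}\zeta=\beta\zeta$ with $\beta\in i\R$, and $\Xi_V\zeta=c\zeta$ with $c\neq0$. The function
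\[
g(u)=(\sin\pi u)^{-\beta}F(u)\zeta=\Big(\frac u{\sin\pi u}\Big)^\beta F_0(u)\zeta
\]
is holomorphic on $|\mathrm{Re}\,u|<1$. By \eqref{EqShift} it satisfies $g(u+1)=c\,s_1g(u)$, so it extends to an entire function.

As $b_\pm$ have real eigenvalues, solutions of \eqref{EqKZ} are $O(e^{\delta|\mathrm{Im}\,u|})$ at both ends of a vertical strip, for every $\delta>0$. As $\beta$ is imaginary, the same holds for $g$. The components of $|c|^{-u}g(u)$ along the eigenspaces of the unitary $s_1$ have Fourier expansions $\sum_ng_ne^{2\pi i(n+\theta)u}$ with $\theta$ real. The growth bound forces $g_n=0$ unless $n+\theta=0$. Hence $g(u)=|c|^ug(0)$.

It follows that $s_1$ and all $F(u)$ preserve $E'$. Then so do the coefficient $F'F^{-1}$ and the sum $b_++b_-=2\hbar D$ of its limits. This proves the claim.

On $H\otimes V$, the operator $s_1$ is multiplication by the function $g\mapsto gsg^{-1}\in\End(V)$ on the first summand, and by $gs'g^{-1}$ on the second. As $V$ varies, the entries of the first function span the $K$-finite functions on $K/K_s$. So if $H'\subseteq\KZ^q_s(M)$, the imprimitivity theorem gives $H'=\Ind\,M_0$ for a $K_s$-submodule $M_0$. Invariance under $D$ shows that $M_0$ is stable under all $x^L-x^R$. Thus $M_0$ is $0$ or $M$.

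Next let $H'$ be the graph of an isomorphism. Taking the trace of $s_1$ over $V$ shows that all characters of $K$ agree on $s$ and $s'$. If $s=s'$, the isomorphism commutes with functions on $K/K_s$, so it is induced by a $K_s$-isomorphism. The latter commutes with $D$, hence is an isomorphism of $G_s$-modules.
\end{proof}

\subsection{Proof of Theorem \ref{TheoDual}}

For an admissible $G_q$-module $H$ and irreducible $V,V'$, let $\chi_H(V,V')$ be the trace of $e^{-h\Omega_V}(\Sigma R)^{-1}c_V$ acting on $\Hom_{U_q}(V',H\otimes V)$. This is an isomorphism invariant of $H$.

\begin{Lem}\label{LemTrace}
For $H=\Gamma(\mu,\nu)$ we have
\[
\chi_H(V,V')=\sum_{\eta\in P}\dim V[\eta]\,\dim V'[\mu+\eta]\;e^{-h(\mu+\eta,\eta)}\,\nu^\eta.
\]
The same formula holds for $H=\KZ^q_s(I_s(\mu,\gamma))$, with $\nu=s^{-1}e^{h\gamma}$.
\end{Lem}
\begin{proof}
Let $H=\Gamma(\mu,\nu)$. Composition with $\varepsilon$ identifies both $\Hom_{U_q}(V',H\otimes V)$ and $\Hom_{U_q}(V',V\otimes H)$ with $\oplus_\eta\Hom(V'[\mu+\eta],V[\eta])$. By \eqref{EqPS}, $c_V$ becomes $f\mapsto q^{-2\rho}\nu f$.

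Write $R=\sum R'\otimes R''$. From $x\otimes1=(1\otimes S^{-1}(x_{(2)}))\Delta(x_{(1)})$ and $(\Delta\otimes\id)R=R_{13}R_{23}$, we see that $\Sigma R$ becomes $f\mapsto\sum R''\mathbf{u}fR'$. Here $\mathbf{u}=\sum S(R'')R'$ is the Drinfeld element, which acts on $V$ by $q^{\Omega_V}q^{-2\rho}$. This map is triangular in $\eta$, with diagonal entries $q^{\Omega_V-(2\rho,\eta)-(\mu+\eta,\eta)}$. The first formula follows.

In the second case, \eqref{EqLegs} shows that we need the trace of $e^{ht_{01}}\Xi_V$ on $E$. Continuing \eqref{EqShift} into the lower half plane gives
\[
s_1^{-1}F(u+1)F(u)^{-1}=F(u)\,e^{ht_{01}}\Xi_V\,F(u)^{-1}.
\]
As $u\to-i\infty$, the left hand side tends to $s_1^{-1}e^{b_-}$. Its trace on $E=\Hom_{K_s}(V',M\otimes V)$ is computed by \eqref{EqEigen}, as $\Hom_{K_s}(V',I_s(\mu+\eta,\gamma-\eta))$ has dimension $\dim V'[\mu+\eta]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoDual}]
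By Proposition \ref{PropIrr}, the listed modules are irreducible and pairwise non-isomorphic. By Theorem \ref{TheoClass}, every irreducible admissible module is of the form $L(\mu,s^{-1}e^{h\gamma})$, with $\gamma\in\mfa$ and $s$ one of our representatives. Fix $\mu$ and $s$, and write $\nu=s^{-1}e^{h\gamma}$ and $H_\gamma=\KZ^q_s(I_s(\mu,\gamma))$.

Suppose first that $I_s(\mu,\gamma)$ is irreducible. Then so is $H_\gamma$, say $H_\gamma\cong L(\mu',\nu')$. Since $H_\gamma$ has the $K$-types of $\Ind_\T^K\C_\mu$, comparing minimal types gives $\mu'\in\mcW\mu$, and we may assume $\mu'=\mu$. Comparing multiplicities then gives $H_\gamma\cong\Gamma(\mu,\nu')$.

So the sums in Lemma \ref{LemTrace} agree for $\nu$ and $\nu'$. By taking linear combinations, we may replace the two weight multiplicity functions by the indicator functions of $\mcW\eta$ and $\mcW(\mu+\eta)$, where $\eta\in P$ lies in a fixed closed chamber containing $\mu$. The sum then runs over $\mcW_\mu\eta$, with $\mcW_\mu$ the stabilizer of $\mu$, and the exponential factor is constant on it. Thus
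\[
\sum_{w\in\mcW_\mu}(w\nu)^\eta=\sum_{w\in\mcW_\mu}(w\nu')^\eta
\]
for all such $\eta$. Linear independence of the characters of a monoid gives $\nu'\in\mcW_\mu\nu$. Hence $H_\gamma\cong L(\mu,\nu)=\Gamma(\mu,\nu)$.

Now let $\gamma$ be arbitrary. The $G_q$-modules are the non-degenerate modules over the convolution algebra $\mathscr{D}$ of the double \cite{VY20}. Let $p\in\mathscr{D}$ be the idempotent of the $K_q$-type with extremal weight $\mu$. The characters of the finite dimensional $p\mathscr{D}p$-modules $pH_\gamma$ and $p\Gamma(\mu,\nu)$ are continuous in $\gamma$ and agree on a dense set. So they agree everywhere, and $pL(\mu,\nu)$ is a composition factor of $pH_\gamma$. By exactness and Proposition \ref{PropIrr}, $H_\gamma$ has a composition series with factors $\KZ_s^q(M)$, where $M$ runs through the composition factors of $I_s(\mu,\gamma)$. An irreducible $\mathscr{D}$-module $L$ with $pL\neq0$ is determined by $pL$. Hence $L(\mu,\nu)$ is one of these factors.

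It remains to show that $M$ is unitarizable if $\KZ^q_s(M)$ is. Realize the Hermitian dual $M^\dagger$ on the space $M$ by means of the auxiliary inner product. It is irreducible with real infinitesimal character. Passing to $M^\dagger$ replaces $D$ by $D^*$, hence $\Xi_V$ by $(\Xi_V^*)^{-1}$. An invariant inner product on $\KZ^q_s(M)$ is therefore given by a positive operator which is an isomorphism $\KZ^q_s(M)\to\KZ^q_s(M^\dagger)$. By Proposition \ref{PropIrr} it is induced by an isomorphism $M\to M^\dagger$. This isomorphism is again positive, so $M$ is unitarizable.
\end{proof}

\section{The continuous fields of quantum $K$, quantum $AN$ and quantum $G$}

\subsection{Statement of the main theorem}

\begin{Theorem}\label{TheoMain}
Let $G=KAN$ be any connected complex reductive group.
\begin{enumerate}
\item The algebras $\mcO_\mbq(K)$, $\mcO_\mbq(AN)$ and $\mcO^\R_\mbq(G)$ are strongly C$^*$-faithful, continuous, type $I$ Hopf $\msR$-algebras.
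\item Their hulls are continuous fields of locally compact quantum groups over $(0,\infty)$, with fibers $C(K)$, $C_0(AN)$ and $C_0(G)$ at $q=1$.
\item In each of the three cases, $q\mapsto\|\omega_q\|_r$ and $q\mapsto\|\omega_q\|_u$ are continuous on $(0,\infty)$ for all $\omega\in\mcL$. Thus the reduced group C$^*$-algebras and the full group C$^*$-algebras of the fibers form continuous fields, with $\mcL$ as a fundamental family of sections.
\end{enumerate}
\end{Theorem}

\subsection{Haar weights and proof of (1) and (2)}

For $q\neq1$ and $\lambda\in\widetilde P^+$, let $\psi_\lambda$ be the state on $\End(V_\lambda)$ proportional to $\Tr(q^{-2\rho}\,\cdot)$, and put $\varpi_{q,\lambda}=(\Phi_q\otimes\psi_\lambda\pi_\lambda)\iota$. For $x\in\mfa$, put $\varpi_{1,x}(a)=\int_{K\times K}a(ge^xg')\,dg\,dg'$.

\begin{Lem}\label{LemSph}
These states are left and right $K_q$-invariant. For $a\in\mcO^\R_\mbq(G)$ there is a continuous function $\hat a$ on $\Theta\times\mfa$, invariant under $\mcW$, with
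\[
\varpi_{q,\lambda}(a)=\hat a(q,h(\lambda+\rho)),\qquad\varpi_{1,x}(a)=\hat a(1,x).
\]
One can take $\hat C_V(q,x)=\Tr_V(e^{2x})/\Tr_V(q^{2\rho})$.
\end{Lem}
\begin{proof}
Left invariance is clear. For irreducible $V$, the operator $(\id\otimes\varpi_{q,\lambda})Z_V$ is a partial quantum trace of the intertwiner $R_{21}R$ of $V\otimes V_\lambda$. So it is a scalar, and applying $\tr_V$ shows that this scalar is $\varpi_{q,\lambda}(C_V)$. By \eqref{EqAv} we get $\varpi_{q,\lambda}=\varpi_{q,\lambda}E_rE_l$. This proves right invariance, and reduces the remaining claim to $a=C_V$.

The central element $C_V$ can be evaluated on a lowest weight vector of $V_\lambda$, on which $R$ acts as $Q$. With $w_0\in\mcW$ the longest element, we obtain
\[
\Tr_V(q^{2\rho})\,\pi_\lambda(C_V)=\sum_\eta\dim V[\eta]\,q^{2(\eta,\rho-w_0\lambda)}=\Tr_V(e^{2h(\lambda+\rho)}).
\]
At $q=1$ the formula is immediate.
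\end{proof}

Put $j(x)=\prod_{\alpha>0}\sinh^2(\alpha,x)$. Let $d\lambda$ be the Haar measure on $\widetilde P$ for which it has covolume one in $\mfa$. Define
\[
\psi_q=|h|^{\dim\mfa}\int_{\widetilde P^+}j(h(\lambda+\rho))\,\psi_\lambda\pi_\lambda\,d\lambda,\qquad\varphi_q=\Phi_q\otimes\psi_q\quad(q\neq1),\qquad\varphi_1=\frac1{|\mcW|}\int_\mfa j(x)\,\varpi_{1,x}\,dx.
\]
By the Weyl formula, $j(h(\lambda+\rho))$ is proportional to the square of the quantum dimension of $V_\lambda$. So $\psi_q$ is the right Haar weight of the quantum $AN$, which by Lemma \ref{LemAN} is the product of $\R^n$ and the co-opposite discrete dual of $K_{\mathrm{sc},q}$. The formula for $\varphi_1$ is that of the Haar measure of $G$ in polar coordinates. Hence $\varphi_1=\Phi_1\otimes\psi_1$, with $\psi_1$ a right Haar measure on $AN$.

\begin{proof}[Proof of Theorem \ref{TheoMain}(1) and (2)]
Let $f\in C_c(\R)$ and $a\in\mcO^\R_\mbq(G)$. The function $\hat C$ is proper because $V_*$ is faithful and self-dual. So $F=j\cdot f(\hat C)\,\hat a$ is continuous with compact support. As $j$ vanishes on the walls,
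\[
\varphi_q(f(C)a)=\frac{|h|^{\dim\mfa}}{|\mcW|}\int_{\widetilde P}F(q,h\lambda)\,d\lambda\quad(q\neq1),\qquad\varphi_1(f(C)a)=\frac1{|\mcW|}\int_\mfa F(1,x)\,dx.
\]
The first expression is continuous for $q\neq1$, and as $q\to1$ it is a Riemann sum for the second. By approximation with fixed support, $q\mapsto\varphi_q(a_q)$ is continuous for every $a$ of bounded support. The same then holds for $\psi_q=\varphi_q(1\otimes\cdot)$, and it is clear for $\Phi_q$. All three functionals are faithful. Now Lemmas \ref{LemCont} and \ref{LemControl} and Proposition \ref{PropIwa} give (1), and Proposition \ref{PropDens} gives the density conditions.

Define $\kappa$ and $\tau$ by
\[
\kappa(X_V)=\mbq^{\rho}X_V^{-1}\mbq^{-\rho},\qquad\tau_t(X_V)=q^{-2it\rho}X_Vq^{2it\rho}.
\]
The map $\kappa$ is an involutive $*$-anti-automorphism of each of our algebras, reversing the coproduct. It permutes the admissible representations by transposition, so $\kappa(C)$ is again a control, and $\kappa$ extends to the hulls, preserving bounded supports. The $\tau_t$ are conjugations by elements of $\T$. They fix $C$ and multiply the entries of $X_V$ by powers of $q^{it}$, so they act continuously on the hulls.

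For the quantum $K$ and $AN$, these are the usual formulas for the unitary antipode and the scaling group. The modular groups of $\Phi_q$, $\psi_q$ and $\psi_q\kappa$ also fix $C$ and multiply the entries of $U_V$ and $T_V$ by powers of $q^{it}$. So Definition \ref{DefField} is satisfied for $K$ with $d=1$, and for $AN$ with left Haar weight $\psi\kappa$ and $d=a_{2\rho}$.

It remains to treat $G$. The weight $\varphi_q$ is faithful, KMS and $\tau$-invariant, and its modular group acts on the hull by Proposition \ref{PropIwa}. For $a$ of bounded support, Lemma \ref{LemSph} and right invariance of $\psi_q$ give
\[
(\varphi_q\otimes\pi_K)\Delta(a)=\varphi_q(a)1,\qquad(\varphi_q\otimes\pi_{AN})\Delta(a)=\varphi_q(a)1.
\]
By coassociativity, $\iota((\varphi_q\otimes\id)\Delta(a))=\varphi_q(a)1$. So $\varphi_q$ is right invariant, first on elements of bounded support and then, by monotone convergence, on all positive elements. Moreover, $\kappa$ commutes with $E_rE_l$ and takes $V_\lambda$ to its conjugate, so $\varpi_{q,\lambda}\kappa=\varpi_{q,-w_0\lambda}$. Hence $\varphi_q=\varphi_q\kappa$ is also left invariant, and $G_q$ is a unimodular locally compact quantum group. Its unitary antipode and scaling group are $\kappa$ and $\tau$, since the morphisms $\pi_K,\pi_{AN}$ intertwine these structure maps \cite{KV00} and $\iota$ is injective.
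\end{proof}

\subsection{Proof of (3) for the reduced norms}

For the quantum $K$ the full and reduced norms coincide by compactness. For the quantum $AN$ they coincide by coamenability of $K_{\mathrm{sc},q}$ if $q\neq1$, and by solvability if $q=1$. In these two cases, (3) follows from Proposition \ref{PropSemi}.

For $G$, let $\ell(\omega)=(\omega\otimes\id)\mathbb{W}^*$, so that $\ell(\omega)\Lambda(y)=\Lambda((\omega\otimes\id)\Delta(y))$ and $\|\ell(\omega)\|=\|\overline\omega\|_r$. By density it suffices to show that $q\mapsto\|\ell(\omega_q)\|$ is continuous for $\omega=\omega_x$, where $x=ea$ with $e$ a local unit and $a\in\mcO^\R_\mbq(G)$.

Such an $x$ is $K_q$-finite on both sides. By invariance of $\varphi$, convolving $\omega_x$ on either side with a functional on $\mcO_q(K)$ amounts to translating $x$. It follows that $\ell(\omega_q)=(p\otimes1)\ell(\omega_q)(p\otimes1)$ on $L^2(\Phi_q)\otimes L^2(\psi_q)$, where $p$ projects onto a finite sum of Peter--Weyl blocks independent of $q$. Choose an orthonormal basis $u_i\in\mcO_q(K)$ of the range of $p$, depending continuously on $q$, and put $\nu_i=\Phi(u_i^*\pi_K(\cdot))$. The $(i,l)$-entry of $\ell(\omega)$ is induced by
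\[
z\mapsto((\omega*\nu_i)\otimes\pi_{AN})\Delta(u_l\otimes z)=(\omega_{il}\otimes\id)\Delta(z),\qquad\omega_{il}=(\omega*\nu_i)(u_l\otimes\cdot).
\]
By the remark on translations, $\omega*\nu_i=\omega_{x_i}$ for a section $x_i$ of bounded support. So $\omega_{il}=\psi(x_{il}\,\cdot)$, where $x_{il}=(\Phi\otimes\id)(x_i(u_l\otimes1))$ has bounded support in $C_{0,\mbq}(AN)$.

The map $z\mapsto zd$ induces a unitary from $L^2(\psi_q)$ to the GNS-space of the left Haar weight of $AN$. It transforms the above entry into $\ell(\omega_{il}(\cdot\,d^{-1}))$, and $\omega_{il}(\cdot\,d^{-1})$ belongs to the algebra $\mcL$ of $AN$. Thus $\ell(\omega)$ is a finite matrix over the dual field of $AN$, which we know to be continuous. Its norm is therefore continuous. \qed

\subsection{Proof of (3) for the full norm}

Assume first that $K$ is simply connected semisimple. Section \ref{SecDual} provides deformations of the unitary representations at $q\neq1$. At $q=1$ we use the functor for $s=1$, without restriction on the infinitesimal character.

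\begin{Lem}\label{LemLimit}
Let $\pi$ be an irreducible unitary representation of $G$, with Harish-Chandra module $H$. Let $\mcV^q$ be the unitary corepresentation associated with $\KZ_1^q(H)$. Then $(\id\otimes\omega_q)\mcV^q\to\pi(\omega_1)$ weakly as $q\to1$, for every $\omega\in\mcL$.
\end{Lem}
\begin{proof}
We take limits along sequences with $h\to0$ and $h\lambda\to x\in\mfa$. Let $H_0\subseteq H$ be a finite sum of isotypic components.

\emph{Step 1.} We show that, for $\xi,\xi'\in H_0$,
\begin{equation}\label{EqSemi}
\langle\xi'\otimes v_\lambda,\Xi_{V_\lambda}(\xi\otimes v_\lambda)\rangle\to\langle\xi',\pi(e^x)\xi\rangle.
\end{equation}
Write $t=t_{HV_\lambda}=t^L+t^R$ and $w(u)=\pi^{-1}\sin\pi u$. The scalar in \eqref{EqLegs} does not contribute to $\Xi_{V_\lambda}$, so we may replace \eqref{EqKZ} by
\begin{equation}\label{EqKZ1}
f'=\big(ih\cot(\pi u)\,t+h(t^L-t^R)\big)f.
\end{equation}
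Then $\Xi_{V_\lambda}$ is the transport from $0$ to $1$ for $\widetilde f=w^{\hbar t}f$, whose equation has the skew-adjoint coefficient $w^{\hbar t}h(t^L-t^R)w^{-\hbar t}$. On $H_0\otimes V_\lambda$, this coefficient is bounded uniformly in $u$ and along our sequence. So replacing $[0,1]$ by $[\eps,1-\eps]$ changes the left hand side of \eqref{EqSemi} by $O(\eps)$, uniformly.

Root vectors map $v_\lambda$ to vectors of norm $O(|\lambda|^{1/2})$. Hence $ht^L(\zeta\otimes v_\lambda)=x^L\zeta\otimes v_\lambda+o(1)$, and likewise for $t^R$, uniformly for $\zeta=\pi(g)\xi$ with $g$ in a compact set. It follows that
\[
u\mapsto\pi\big(w(u)^{ix/\pi}e^{(u-\eps)x}\big)\xi\otimes v_\lambda
\]
solves \eqref{EqKZ1} on $[\eps,1-\eps]$ up to an error which is uniformly $o(1)$. As transport is unitary, Duhamel's formula, applied on each isotypic component, shows that it is within $o(1)$ of the true solution with the same initial value. At the endpoints, $w^{\pm\hbar t}$ acts on $H_0\otimes v_\lambda$ as $\pi(w^{\mp ix/\pi})$ up to $o(1)$. So the truncated matrix coefficient tends to $\langle\xi',\pi(e^{(1-2\eps)x})\xi\rangle$. Letting $\eps\to0$ proves \eqref{EqSemi}.

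\emph{Step 2.} We show that, for $a\in\mcO^\R_\mbq(G)$ and $\xi,\xi'\in H_0$,
\begin{equation}\label{EqSphLim}
\varpi_{q,\lambda}(a\,\mcV^q_{\xi',\xi})\to\varpi_{1,x}(a\,\pi_{\xi',\xi}).
\end{equation}
It suffices to treat the entries of $X_VY_W\mcV^q$. This is the corepresentation \eqref{EqCorep} for the tensor product half-braiding $c$ on $V\otimes W\otimes H$, where $V$ and $W$ carry the half-braidings $\Sigma R$ and $\Sigma R_{21}^{-1}$. By bi-invariance of $\varpi_{q,\lambda}$, only the coefficients between $K_q$-invariant vectors $m,m'\in V\otimes W\otimes H_0$ contribute. For those, the value of $\varpi_{q,\lambda}$ is the scalar $(1\otimes m'^*)c_{V_\lambda}(m\otimes1)\in\End_{U_q}(V_\lambda)$.

This scalar is unchanged by a tensor equivalence, so we may compute it with the associator $\Psi$. This replaces $m,m'$ by classical invariant vectors, through twists on the fixed space $V\otimes W\otimes H_0$ which tend to $1$. Up to flips, $c_{V_\lambda}$ becomes the product of $e^{ht_{VV_\lambda}}$, $e^{-ht_{WV_\lambda}}$ and $\Xi_{V_\lambda}$, with associators inserted. These associators preserve $V\otimes W\otimes H_0\otimes V_\lambda$. There their arguments are uniformly bounded skew-adjoint operators, with commutators of norm $O(h^2(1+|\lambda|))=o(1)$.

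The limit defining $\Psi$ is uniform on bounded sets of skew-adjoint pairs, so $\Psi$ is compatible with $*$-homomorphisms. It equals $1$ on commuting pairs. Passing to bounded sequences modulo null sequences, we see that our associators tend to $1$ in norm. Evaluating the scalar on $v_\lambda$ and using Step 1, we find the limit $\langle m',(e^x\otimes e^{-x}\otimes\pi(e^x))m\rangle$. This is the classical value, which proves \eqref{EqSphLim}.

\emph{Step 3.} As \eqref{EqSphLim} holds along all our sequences, the convergence is uniform for bounded $h\lambda$. So the Riemann sums defining $\varphi_q(f(C)a\,\mcV^q_{\xi',\xi})$ converge to $\varphi_1(f(C)a\,\pi_{\xi',\xi})$. The lemma follows by density.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{TheoMain}]
By Proposition \ref{PropSemi}, only lower semicontinuity of $q\mapsto\|\omega_q\|_u$ remains. The norm is lower semicontinuous for the weak operator topology. So it suffices to extend each irreducible unitary corepresentation at a point $q_0$ to a family $\mcV^q$ for which $(\id\otimes\omega_q)\mcV^q$ is weakly continuous at $q_0$.

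For $q_0=1$ this is Lemma \ref{LemLimit}. For $q_0\neq1$, Theorems \ref{TheoClass} and \ref{TheoDual} show that the corepresentation comes from $\KZ_s^{q_0}(M)$ with $M$ unitary. Let $\mcV^q$ come from $\KZ^q_s(M)$. For each $\lambda$, the $K$-finite matrix coefficients of the two factors in \eqref{EqCorep} are continuous in $q$. If $x$ has bounded support, then near $q_0$ the functional $\omega_{x,q}$ involves only finitely many $\lambda$. This gives the required continuity for $\omega_x$, and by density for all $\omega\in\mcL$.

Finally, let $K$ be arbitrary. Take the covering $K'\to K$ of \eqref{EqCover}, with finite central kernel $K_0$, and let $G'$ be the complexification of $K'$. After rescaling the inner product, which only reparametrizes $\Theta$, our constructions apply to $K'$. The field of $G'$ is the product of that of $G_{\mathrm{sc}}$ with the constant field of $(\C^\times)^n$. Its full dual field $C^*(G_{\mathrm{sc},q})\otimes C_0(\Z^n\times\R^n)$ is therefore continuous.

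By Proposition \ref{PropIwa}, $C_{0,\mbq}(G)$ is the algebra of $K_0$-invariants in $C_{0,\mbq}(G')$, with the restricted Haar weights. The unitary representations of $G_q$ are those of $G'_q$ which are trivial on $K_0$. For $x\in C_{0,\mbq}(G)$ of bounded support, the functional $\omega_x$ on $G'_q$ acts as zero in all other irreducible representations. So its full norms for $G_q$ and for $G'_q$ agree, and continuity follows.
\end{proof}

\end{document}
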